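\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem*{conjecture}{Conjecture}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\on}[1]{\operatorname{#1}}

\begin{document}
\title{Nef Divisors on Moduli Spaces of K3 Surfaces\\ and Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
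\maketitle

\setcounter{section}{-1}
\section{Introduction}

For an even lattice $\Lambda$ of signature $(2,n)$ let $\calD_\Lambda$ be the
associated domain of type IV. We write $\calF_\Lambda$ for its quotient by the
group $\widetilde{\on{O}}{}^+(\Lambda)$ of isometries which preserve
$\calD_\Lambda$ and act trivially on $\Lambda^*/\Lambda$. The moduli spaces of
polarized K3 surfaces are of this form with $n=19$. We write $\calA_{g,\bd}$
for the moduli space of complex abelian varieties with a polarization of type
$\bd=(d_1,\ldots,d_g)$. Both spaces have a \emph{perfect cone
compactification}, whose definition is recalled in Section~3. It carries the
$\QQ$-line bundle $L$ of weight $1$ modular forms and the boundary divisor $D$,
both taken in the orbifold sense.

For principal polarizations it is known when $aL-bD$ is nef. Hulek \cite{Hu}
found the answer $a\geq12b\geq0$ for $g=2,3$, with one proof based on a theorem
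of Weissauer \cite{We}. Hulek and Sankaran \cite{HS} treated $g=4$, and
Shepherd-Barron \cite{SB} proved the same answer on the perfect cone
compactification for all $g$. We show that the constant $12$ also governs K3
surfaces of every degree and abelian varieties of every polarization type. Our
main result is the following sharp slope inequality.

\begin{theorem}\label{k3}
Let $f:X\to C$ be a semistable projective family of K3 surfaces over a smooth
projective curve. Let $k_s$ be the number of double curves of a Kulikov model
at $s\in C$ if this is of type II, and let $t_s$ be its number of triple points
if it is of type III. Then
$$
\sum_{\text{type II}}k_s+\sum_{\text{type III}}\sqrt{2t_s}\ \leq\
12\deg f_*\omega_{X/C}.
$$
Equality is attained by non-isotrivial families of either type. If it holds for
a non-isotrivial family, then the general fibre has Picard number at least
$18$.
\end{theorem}

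This is an analogue of the formula $\deg\Delta=12\deg f_*\omega$ for the
discriminant of an elliptic fibration. We prove a stronger inequality for all
variations of Hodge structure of K3 type with $n\leq20$
(Theorem~(\ref{main})). It leads to

\begin{theorem}\label{orth}
Let $3\leq n\leq21$ and suppose that $\Lambda$ contains two orthogonal
hyperbolic planes. Then $aL-bD$ is nef on $\calF_\Lambda^\perf$ exactly when
$a\geq12b\geq0$, and ample exactly when $a>12b>0$.
\end{theorem}

This covers polarized K3 surfaces, cubic fourfolds, and polarized hyperk\"ahler
manifolds of all known deformation types. The extension to non-principal
polarizations, which was suggested in \cite{Hu}, reads as follows.

\begin{theorem}\label{siegel}
Let $g\geq2$ and let $\bd$ be arbitrary.

\noindent{\rm(i)} The divisor $aL-bD$ is nef on $\calA_{g,\bd}^\perf$ exactly
when $a\geq12b\geq0$, and ample exactly when $a>12b>0$.

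\noindent{\rm(ii)} Let $d_g$ be squarefree and let $D_i$ be the components of
$D$. A $\QQ$-Cartier divisor $aL-\sum b_iD_i$ is nef exactly when $a\geq12b_i$
for all $i$ and it is non-negative on the curves contracted in the Satake
compactification.
\end{theorem}

For $g\geq3$ the classes $L$ and $D_i$ span all divisor classes over $\QQ$, by
Borel's theorem on $H^2$ of arithmetic groups (see \cite{Ha}). Thus (ii)
describes the whole nef cone. The following two corollaries are easy
consequences.

\begin{corollary}\label{szpiro}
If the family in Theorem~(\ref{k3}) is not isotrivial, $C$ has genus $q$ and
there are $m$ fibres of type II or III, then
$\sum k_s+\sum\sqrt{2t_s}\leq12(2q-2+m)$.
\end{corollary}

\begin{corollary}\label{canonical}
{\rm(i)} If $13\leq n\leq21$ and $\Gamma\subset\widetilde{\on{O}}{}^+(\Lambda)$
is neat and of finite index, then the perfect cone compactification of
$\calD_\Lambda/\Gamma$ is its canonical model.

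\noindent{\rm(ii)} On the cover of $\calA_{g,\bd}^\perf$ of full level $m\geq3$
the canonical divisor is nef exactly for $m(g+1)\geq12$, and ample exactly for
$m(g+1)>12$.
\end{corollary}

In the orthogonal case the role of theta functions is played by Borcherds' form
of weight $12$ on $II_{2,26}$ \cite{Bo}. Its quasi-pullbacks were applied to
families of K3 surfaces in \cite{BKPS} and to the Kodaira dimension in
\cite{GHS}. Gritsenko \cite{Gr} showed that its vanishing orders at the
one-dimensional cusps are Coxeter numbers. A single embedding of $\Lambda$ into
$II_{2,26}$ does not give the constant $12$. We use an induction which
alternates two steps: we discard all roots orthogonal to the family, and we
embed the remaining lattice again, not necessarily primitively, so that many
roots are orthogonal to it. Theorem~(\ref{siegel}) is reduced to the theorem of
Shepherd-Barron by a version of Zarhin's trick \cite{Za}.

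We do not treat the second Voronoi compactification considered in \cite{Hu},
and on $\calF_\Lambda^\perf$ we determine only the part of the nef cone in the
plane spanned by $L$ and $D$. The bound on $n$ comes from $II_{2,26}$, and we
expect the

\begin{conjecture}
The inequality of Theorem~(\ref{main}), and with it Theorem~(\ref{orth}), holds
without an upper bound on $n$.
\end{conjecture}

\section{Degenerations of K3 type}

In this section and the next, $\Lambda$ is an even lattice of signature $(2,n)$
with $n\geq1$. Roots have square $-2$, root lattices are negative definite, and
$U$ is the hyperbolic plane.

A \emph{family of type $\Lambda$} over a smooth projective curve $C$ is a
polarized variation of Hodge structure on the complement of a finite set, with
fibre $\Lambda$, Hodge numbers $(1,n,1)$ and unipotent local monodromies
$\exp N_s$. Let $\lambda$ be the degree of the canonical extension of
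$H^{2,0}$. If the period map is constant, then $\lambda=0$ and all $N_s$
vanish. We exclude this case, so that $\lambda>0$. Sums over $s$ are taken over
the points with $N_s\neq0$.

Let $e\in\Lambda$ be primitive and isotropic. The lattice
$K_e=(e^\perp\cap\Lambda)/\ZZ e$ has signature $(1,n-1)$. Choose an isotropic
$e'\in\Lambda_\QQ$ with $(e,e')=1$ and identify $K_e\otimes\QQ$ with
$\{e,e'\}^\perp$. The vectors
$$
\Omega(z)=e'+z-\tfrac12z^2e
$$
identify $\calD_\Lambda$ with the tube domain $\on{Im}z\in\calC_e$, where
$\calC_e$ is one half of the positive cone of $K_e\otimes\RR$. For
$v\in K_e\otimes\QQ$ let $e\wedge v$ be the map $x\mapsto(x,e)v-(x,v)e$. Its
exponential acts by $z\mapsto z+v$.

By the nilpotent orbit theorem \cite{Sch} each $N_s$ has the form
$e_s\wedge v_s$ with $v_s\in\overline{\calC}_{e_s}$. In a local parameter $t$
at $s$ the period map is
\begin{equation}\label{orbit}
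z(t)=\frac{\log t}{2\pi i}\,v_s+z_0(t),
\end{equation}
where $z_0$ is holomorphic at $0$ and $cv_s+\on{Im}z_0(0)\in\calC_{e_s}$ for
large $c$. The vector $\Omega(z(t))$ generates the canonical extension of
$H^{2,0}$.

For a non-zero rational vector $v\in\overline{\calC}_e$ we put
$$
|v|=\begin{cases}
\sqrt{2v^2}&\text{if }v^2>0,\\
c&\text{if }v=cf\text{ with $c>0$ and $f\in K_e$ primitive and isotropic},
\end{cases}
$$
and we define
$$
\delta_\Lambda(e\wedge v)=\sup\Big\{\sum|v_j|\ ;\ v=\sum v_j,\
0\neq v_j\in\overline{\calC}_e\text{ rational}\Big\}.
$$
This depends only on $N=e\wedge v$. Indeed, if $v^2>0$, then $N$ determines
$\pm e$. If $v^2=0$, then $\delta_\Lambda(N)$ is the number $c>0$ for which
$N/c$ is primitive in $\bigwedge^2\Lambda$.

A finite base change multiplies both $\lambda$ and $\sum\delta_\Lambda(N_s)$ by
its degree. We shall therefore make such base changes freely.

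\begin{lemma}\label{degree}
Let $F$ be a modular form of weight $k$ for the monodromy group, possibly with
a character of finite order, which does not vanish identically along the period
map. Suppose that $(w,v_s)\geq m_s$ for all $w$ occurring in the Fourier
expansion $F=\sum a(w)e^{2\pi i(w,z)}$ at $e_s$. Then $\sum m_s\leq k\lambda$.
\end{lemma}

\begin{proof}
By (\ref{orbit}) we can write $\on{Im}z(t)=(-\frac1{2\pi}\log|t|-c)v_s+y(t)$,
where $y(t)$ stays in a compact subset of $\calC_{e_s}$. The Fourier series
converges absolutely and locally uniformly, so $F(z(t))=O(|t|^{m_s})$. A power
$F^l$ is thus a non-zero section of a line bundle of degree $lk\lambda$ on $C$
which vanishes to order at least $lm_s$ at $s$.
\end{proof}

The function $\delta$ is designed to behave well under two operations, neither
of which changes $\lambda$.

\begin{lemma}\label{change}
Consider a family of type $\Lambda$.

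\noindent{\rm(i)} Let $\Lambda\subset\Lambda_1$ be an inclusion, not
necessarily primitive, into an even lattice of signature $(2,n_1)$. After a
base change the family extends to one of type $\Lambda_1$, and
$\delta_\Lambda(N_s)\leq\delta_{\Lambda_1}(N_s)$.

\noindent{\rm(ii)} Let $R\subset\Lambda$ be generated by all roots orthogonal
to the image of the period map, and put $\Lambda'=R^\perp$. After a base change
the family restricts to one of type $\Lambda'$, and
$\delta_\Lambda(N_s)\leq\delta_{\Lambda'}(N_s)$.
\end{lemma}

\begin{proof}
(i) We may assume that the monodromy acts trivially on $\Lambda^*/\Lambda$.
Extended by the identity on $\Lambda^\perp$, it then preserves $\Lambda_1$.
Write $e=je_1$ with $j\geq1$ and $e_1$ primitive in $\Lambda_1$. Then $K_e$
embeds isometrically in $K_{e_1}$ and $e\wedge v=e_1\wedge jv$. The value of
$|jv|$ in $K_{e_1}$ is at least the value of $|v|$ in $K_e$.

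(ii) The lattice $R$ is negative definite and invariant under monodromy, so we
may assume that the action on $R$ is trivial. Then $e_s$ and $v_s$ are
orthogonal to $R$. We can regard $R$ as a sublattice of $K_{e_s}$, and its
orthogonal complement there is the corresponding lattice for $\Lambda'$.

Let $p$ be the orthogonal projection to this complement. It fixes $v_s$ and
preserves the closed cone. Hence it suffices to show that $|p(v)|\geq|v|$. This
is clear for $v^2>0$, since $p(v)^2\geq v^2$. Let $f$ be primitive and
isotropic. If $f\perp R$, then $p(f)=f$. Otherwise $(f,\alpha)$ is a non-zero
integer for some root $\alpha\in R$. Then
$p(f)^2\geq\frac12(f,\alpha)^2\geq\frac12$, and so $|p(f)|\geq1$.
\end{proof}

From now on $M$ denotes the even unimodular lattice $II_{2,26}$.

\begin{lemma}\label{embed}
If $R_1$ is a root lattice of rank at most $23-n$, then $\Lambda\oplus R_1$ is
isomorphic to a sublattice of $M$. If $n=1$ and $\Lambda$ is isotropic, then
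$\Lambda$ is isomorphic to a sublattice of $2U$.
\end{lemma}

\begin{proof}
The rational space $(\Lambda\oplus R_1)_\QQ$ embeds in $M_\QQ$ by the
Hasse--Minkowski theorem, since the signatures allow this and the codimension
is at least $3$ \cite[63:21 and 66:3]{OM}. So $\Lambda\oplus R_1$ lies in a
maximal even lattice of $M_\QQ$. The maximal even lattices form one genus
\cite[91:2]{OM}. Hence they are unimodular, and therefore isomorphic to $M$. In
the second case $\Lambda_\QQ\cong U_\QQ\oplus\langle a\rangle$ embeds in
$2U_\QQ$, and the same argument applies.
\end{proof}

\section{The Borcherds form}

\begin{theorem}[Borcherds]\label{borcherds}
There is a modular form $\Phi$ of weight $12$ and character $\det$ for
$\on{O}^+(M)$ whose divisor is the sum of the hyperplanes orthogonal to the
roots of $M$, each with multiplicity one. For every primitive isotropic
$e\in M$, the vectors $\rho\in K_e\cap\overline{\calC}_e$ occurring in its
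Fourier expansion are isotropic and are orthogonal to no root of $K_e$.
\end{theorem}

\begin{proof}
See \cite[Section~10, Example~2]{Bo} and \cite{BKPS}. The vectors $\rho$ are
the positive multiples of the isotropic vectors which define the Leech lattice.
A change of $e'$ translates $z$ by a rational vector and does not affect which
vectors occur.
\end{proof}

Let $R\neq0$ be a root lattice whose irreducible components have ranks $n_i$
and Coxeter numbers $h_i$. We put
$$
\mu=\frac1{24}\sum n_ih_i,\qquad\nu=\frac1{24}\sum n_ih_i^2.
$$
Thus $R$ has $12\mu$ positive roots. We call $R$ \emph{rich} if
$$
\nu>\mu^2+\mu+1.
$$

\begin{lemma}\label{weyl}
Let $\rho\in K_e$ be as in Theorem~(\ref{borcherds}), let $0\neq R\subset K_e$
be a root lattice, and let $v\in\overline{\calC}_e$ be a non-zero rational
vector orthogonal to $R$. Then
$$
(\rho,v)\geq\sqrt{\nu+\mu}\,|v|\quad\text{if }v^2>0,\qquad
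(\rho,v)\geq(\max h_i)\,|v|\quad\text{if }v^2=0.
$$
If $R$ is rich, then both constants are greater than $1+\mu$.
\end{lemma}

\begin{proof}
Write $\rho=w+\rho_R$ with $w\perp R$ and $\rho_R\in R^*$. The weight $\rho_R$
is non-zero on every root. For a suitable choice of simple roots it is
therefore a combination of the fundamental weights with all coefficients at
least $1$. For the positive definite form these weights have non-negative
products, so $\rho_R$ is at least as long as their sum, the Weyl vector. By the
formula of Freudenthal and de Vries,
$$
w^2=-\rho_R^2\geq\frac1{12}\sum n_ih_i(h_i+1)=2(\nu+\mu).
$$
As $w\in\calC_e$, the first claim follows from
$(\rho,v)=(w,v)\geq\sqrt{w^2v^2}$.

For the second claim we may take $v=f$ primitive. Put $m=(\rho,f)$. Then $m>0$,
because otherwise $\rho$ would be proportional to $f$ and hence orthogonal to
$R$. If $\alpha$ is a root of $R$, then so is $\alpha+jf$ of $K_e$ for every
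$j\in\ZZ$. It follows that the linear form $(\rho,\cdot)/m$ takes values in
$\frac1m\ZZ\setminus\ZZ$ on the roots of $R$. The affine Weyl group preserves
this property and moves the form into the fundamental alcove. There its value
is at least $1/m$ on each simple root, and less than $1$ on the highest root of
the $i$-th component. That root is a sum of $h_i-1$ simple roots, so
$m\geq h_i$.

Finally, if $R$ is rich, then $\nu+\mu>(1+\mu)^2$ and
$\max h_i\geq\nu/\mu>1+\mu$.
\end{proof}

\begin{proposition}\label{pullback}
Consider a family of type $M$, and let $R\neq0$ be generated by all roots
orthogonal to the image of the period map.

\noindent{\rm(i)} If $(\rho,v_s)\geq m_s$ for all $\rho$ occurring in the
expansion of $\Phi$ at $e_s$, then $\sum m_s\leq12(1+\mu)\lambda$.

\noindent{\rm(ii)} If $R$ is rich, then $\sum\delta_M(N_s)<12\lambda$.
\end{proposition}

\begin{proof}
We may assume that the monodromy acts trivially on $R$. Put $\Lambda'=R^\perp$
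and consider the quasi-pullback
$$
F=\left.\frac{\Phi(\Omega)}{\prod_{\alpha>0}(\Omega,\alpha)}
\right|_{\calD_{\Lambda'}},
$$
where $\alpha$ runs through the $r=12\mu$ positive roots of $R$. This is a
holomorphic form of weight $12+r=12(1+\mu)$ for the monodromy group. It
vanishes only on the hyperplanes of roots outside $R$. None of these countably
many hyperplanes contains the image of the period map, so $F$ does not vanish
identically along it.

At $e=e_s$ choose $e'\in\Lambda'_\QQ$ and write $z=z'+z''$ with $z'\perp R$ and
$z''\in R\otimes\CC$. Then
$$
\Phi(z'+z'')=F(z')\prod_{\alpha>0}(z'',\alpha)+
(\text{terms of order $>r$ in }z'').
$$
So $F$ is a constant multiple of the $r$-th derivative of $\Phi$ in a general
direction of $R\otimes\CC$, evaluated at $z''=0$. Every vector $w$ in the
Fourier expansion of $F$ is therefore the projection to $R^\perp$ of some
$\rho$ in the expansion of $\Phi$. In particular $(w,v)=(\rho,v)$ for
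$v\perp R$, and (i) follows from Lemma~(\ref{degree}).

If $R$ is rich, Lemma~(\ref{weyl}) gives a constant $c>1+\mu$, depending only
on $R$, with $(\rho,v)\geq c|v|$ for all $v\perp R$ as above. Summing over a
decomposition of $v_s$ and using Lemma~(\ref{change})(ii) we obtain
$$
(\rho,v_s)\geq c\,\delta_{\Lambda'}(N_s)\geq c\,\delta_M(N_s).
$$
Now (ii) follows from (i).
\end{proof}

\begin{lemma}\label{rich}
A root lattice $R$ is rich in each of the following cases:

\noindent{\rm(a)} $R\supset A_3$ and $\on{rank}R\leq6$;

\noindent{\rm(b)} $R\supset D_4$ and $\on{rank}R\leq10$;

\noindent{\rm(c)} $R\supset E_8$ and $\on{rank}R\leq18$;

\noindent{\rm(d)} $R\supset2E_8$, $\on{rank}R\leq24$ and $R\neq3E_8$.
\end{lemma}

\begin{proof}
All terms in $\nu-2\mu=\frac1{24}\sum n_ih_i(h_i-2)$ are non-negative, and
$\nu\geq24\mu^2/\on{rank}R$ by the Cauchy--Schwarz inequality. This gives two
lower bounds for $\nu$. The table shows a range in which each of them exceeds
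$\mu^2+\mu+1$.
$$
\begin{array}{c|cc|cc}
&\text{first bound}&\text{range}&\text{second bound}&\text{range}\\\hline
\text{(a)}&2\mu+1&0<\mu<1&4\mu^2&\mu\geq1\\
\text{(b)}&2\mu+4&0<\mu\leq2&12\mu^2/5&\mu\geq2\\
\text{(c)}&2\mu+280&0<\mu\leq4&4\mu^2/3&\mu\geq4
\end{array}
$$
In case (d) we have $R=2E_8\oplus R_0$, where $R_0\neq E_8$ has rank at most
$8$. Such a lattice has at most $128$ roots, the number for $E_7\oplus A_1$.
Hence $\mu=20+\mu_0$ with $0\leq\mu_0<6$, and $\nu\geq600+3\mu_0^2$. This gives
$$
\nu-\mu^2-\mu-1\geq179-41\mu_0+2\mu_0^2>5.\qedhere
$$
\end{proof}

\begin{theorem}\label{main}
Let $\Lambda$ be an even lattice of signature $(2,n)$ with $n\leq20$. Every
family of type $\Lambda$ satisfies
$$
\sum_s\delta_\Lambda(N_s)\leq12\lambda.
$$
If equality holds and $\lambda>0$, then the periods lie in the complexification
of a subspace of $\Lambda_\QQ$ of dimension at most $4$.
\end{theorem}

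\begin{proof}
First let $\Lambda=2U$. The domain is the product of two upper half planes, and
$\Delta(\tau_1)\Delta(\tau_2)$ is a form of weight $12$ without zeros. All
primitive isotropic vectors are equivalent, and $K_e=U$. For $v=(x,y)$ in the
closed cone we have $|v|\leq x+y$, while $(w,v)\geq x+y$ for every $w$ in the
Fourier expansion. Lemma~(\ref{degree}) gives the inequality. The case $n=1$
follows by Lemmas~(\ref{embed}) and (\ref{change})(i), since all $N_s$ vanish
if $\Lambda$ is anisotropic.

For $n\geq2$ we use induction on $n$. Choose $R_1$ according to the table
$$
\begin{array}{c|cccc}
n&2,\ldots,7&8,\ldots,15&16,\ldots,19&20\\\hline
R_1&2E_8&E_8&D_4&A_3
\end{array}
$$
and embed $\Lambda\oplus R_1$ into $M$ by Lemma~(\ref{embed}). Let $R\subset M$
be generated by all roots orthogonal to the image of the period map, and put
$\Lambda'=R^\perp$. Then $R\supset R_1$, and by Lemma~(\ref{change})
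$$
\delta_\Lambda(N_s)\leq\delta_M(N_s)\leq\delta_{\Lambda'}(N_s).
$$
If $\on{rank}R>26-n$, then $\Lambda'$ has smaller rank than $\Lambda$ and the
induction hypothesis applies to it. If $R=3E_8$, then $\Lambda'\cong2U$, which
has been dealt with. In all remaining cases $R$ is rich by Lemma~(\ref{rich}),
and Proposition~(\ref{pullback})(ii) gives a strict inequality. The statement
about equality follows as well, because none of these steps changes the
smallest rational subspace whose complexification contains the periods.
\end{proof}

\begin{proof}[Proof of Theorem~(\ref{k3})]
The primitive cohomology of the fibres is a family of type $\Lambda$ with
$n=19$, and $\lambda=\deg f_*\omega_{X/C}$. By results of Friedman and Scattone
(\cite{FS}, see also \cite[Section~3]{AE}), the vector $v_s$ has square $t_s$
in type III, and is $k_s$ times a primitive isotropic vector in type II. Hence
$\delta_\Lambda(N_s)\geq\sqrt{2t_s}$, resp.\ $\delta_\Lambda(N_s)=k_s$.
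Theorem~(\ref{main}) gives the inequality and the assertion on the Picard
number.

To see that equality occurs, let $E$ be a non-isotrivial semistable elliptic
fibration, with singular fibres of type $I_{m_s}$ and Hodge bundle of degree
$\lambda_E$. Then $\sum m_s=12\lambda_E$. After a base change the Shioda--Inose
surfaces of $E\times E'$ form a semistable family whose cohomology contains
$H^1(E)\otimes H^1(E')\cong2U$ as a direct summand, with algebraic complement
(cf.\ \cite{Mo}). For constant $E'$ we have $v_s=(m_s,0)$, so $k_s=m_s$ and
$\lambda=\lambda_E$. For $E'=E$ we have $v_s=(m_s,m_s)$, so $t_s=2m_s^2$ and
$\lambda=2\lambda_E$.
\end{proof}

\section{Curves meeting the interior}

We now let $\Gamma$ be either a subgroup of finite index in
$\widetilde{\on{O}}{}^+(\Lambda)$, or an arithmetic subgroup of $\on{Sp}(V)$
for a rational symplectic space $V$ of dimension $2g$. At a zero-dimensional
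cusp the domain is a tube $\fu+i\calC$, where $\fu$ is the Lie algebra of the
translations. Let $\calN$ be the set of non-zero $N\in\overline{\calC}$ with
$\exp N\in\Gamma$. In the symplectic case we require in addition that $N$ has
rank one. For $\on{Sp}(2g,\ZZ)$ this requirement does not change the convex
hull of $\calN$, by \cite{BC}. On the cone generated by $\calN$ put
$$
\varphi(y)=\sup\Big\{\sum c_j\ ;\ y=\sum c_jN_j,\ c_j\geq0,\
N_j\in\calN\Big\}.
$$
The cones over the faces of the convex hull of $\calN$ form an admissible
decomposition, see \cite[Chapter~II]{AMRT}, \cite{Ko} and \cite{Lo}. The
function $\varphi$ is linear on each cone. It is the minimum of the linear
functions with which it agrees on the maximal cones, and it equals $1$ on the
primitive generator of each ray.

The \emph{perfect cone compactification} is the toroidal compactification given
by this decomposition. Its boundary $D$ is the $\QQ$-Cartier divisor with
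support function $\varphi$, and $-D$ is ample over the Satake--Baily--Borel
compactification \cite[Chapter~IV]{AMRT}. We compute intersection numbers on
the cover given by a neat subgroup of $\Gamma$, keeping the decomposition and
the function $\varphi$. For a curve $C$ which meets the interior we then have
$$
L.C=\lambda,\qquad D.C=\sum_s\varphi(N_s),
$$
where $N_s$ are the monodromy logarithms on the normalization of $C$.

\begin{proposition}\label{intorth}
In the orthogonal case with $n\leq21$ we have $\sum\varphi(N_s)\leq12\lambda$.
\end{proposition}

\begin{proof}
Let $e\wedge v\in\calN$ and choose $x\in\Lambda^*$ with $(x,e)=1$. Then
$\exp(e\wedge v)x-x$ lies in $\Lambda$ and is congruent to $v$ modulo $\QQ e$.
So $v\in K_e$ and $|v|\geq1$. It follows that $\varphi\leq\delta_\Lambda$, and
Theorem~(\ref{main}) settles the case $n\leq20$.

Let $n=21$. Embed $\Lambda\oplus A_2$ into $M$, and let $R\supset A_2$ be
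generated by all roots orthogonal to the image of the period map. If
$\on{rank}R\geq6$, we apply Lemma~(\ref{change}) and then
Theorem~(\ref{main}) to $R^\perp$. If $\on{rank}R\leq5$ and $R\supset A_3$, we
apply Lemma~(\ref{rich})(a) and Proposition~(\ref{pullback})(ii).

Otherwise $R$ is a sum of copies of $A_1$ and $A_2$, and has at most $7$
positive roots. In terms of $M$, every element of $\calN$ is $e_1\wedge v$ with
$e_1$ primitive and $v\in K_{e_1}$ a non-zero vector orthogonal to $A_2$. For
$A_2$ we have $\nu+\mu=1$ and $h=3$, so Lemma~(\ref{weyl}) gives
$(\rho,v)\geq2$. We can therefore take $m_s=2\varphi(N_s)$ in
Proposition~(\ref{pullback})(i), and obtain $2\sum\varphi(N_s)\leq19\lambda$.
\end{proof}

\begin{proposition}\label{intsiegel}
For every $g\geq1$ and every arithmetic subgroup $\Gamma\subset\on{Sp}(V)$ we
have $\sum\varphi(N_s)\leq12\lambda$.
\end{proposition}

\begin{proof}
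For $\Gamma=\on{Sp}(2g,\ZZ)$ with $g\geq2$ this is contained in the theorem of
Shepherd-Barron that $12L-D$ is nef \cite{SB}. We reduce to that case.

Choose a $\Gamma$-invariant lattice $\Lambda\subset V$ on which the form
$\langle\ ,\ \rangle$ is integral, and which is maximal with these properties.
The exponent $d$ of $\Lambda^*/\Lambda$ is squarefree. Indeed, if $p^2$ divided
$d$, then $\Lambda+\frac dp\Lambda^*$ would be a larger lattice of the same
kind.

By the four squares theorem there is an integral $4\times4$ matrix $q$ with
${}^tq\,q=(d-1)\mathbf 1_4$. We consider
$$
G=\begin{pmatrix}d\,\mathbf 1_4&q\\{}^tq&\mathbf 1_4\end{pmatrix},\qquad
H=(\Lambda^*\otimes\ZZ^4)\oplus(\Lambda\otimes\ZZ^4)\subset V\otimes\QQ^8.
$$
The matrix $G$ is positive definite of determinant $1$. The form
$\langle\ ,\ \rangle\otimes G$ is integral on $H$, since
$d\Lambda^*\subset\Lambda$. It is unimodular, since the discriminants of
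$\Lambda$ and $\Lambda^*$ are inverse to each other. Thus $H$ defines a family
of principally polarized abelian varieties of dimension $8g$. Its Hodge bundle
has degree $8\lambda$ and its monodromy logarithms are $N_s\otimes1$.

Let $\varphi_H$ be the function attached to $\on{Sp}(H)$. It is enough to show
that $\varphi_H(N\otimes1)\geq8$ for $N\in\calN$, because then
$\varphi_H(N_s\otimes1)\geq8\varphi(N_s)$ by concavity. There is a primitive
$v\in\Lambda$ such that the quadratic form of $N$ is a positive integral
multiple of
$$
x\longmapsto k\langle x,w\rangle^2,\qquad\text{where }
\langle\Lambda,v\rangle=k\ZZ,\quad k>0,\quad w=v/k.
$$
We may assume that it equals this form. The number $k$ is the order of $w$ in
$\Lambda^*/\Lambda$ and divides $d$. The linear form $\langle\cdot,w\rangle$
maps $\Lambda^*$ onto $\frac1k\ZZ$ and $\Lambda$ onto $\ZZ$. Modulo its
radical, the quadratic form of $N\otimes1$ on $H$ therefore has the Gram matrix
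$$
\begin{pmatrix}\frac dk\,\mathbf 1_4&q\\{}^tq&k\,\mathbf 1_4\end{pmatrix}.
$$
This is a positive definite unimodular lattice of rank $8$. It is odd, since
$k$ and $d/k$ are coprime. Hence it is $\ZZ^8$ and not $E_8$. So $N\otimes1$ is
a sum of eight integral forms of rank one, as required.
\end{proof}

\section{Curves in the boundary}

We keep the notation of Section~3 and assume $n\leq21$ in the orthogonal case.
Let $F$ be a rational boundary component adjacent to the given cusp. It
corresponds to a face $\calC_F$ of $\calC$, which spans a subspace
$\fu_F\subset\fu$. For $Y\in\calC$ there is a largest element $S(Y)\in\calC_F$
with $Y-S(Y)\in\overline{\calC}$. The projection from the tube domain to $F$ is
linear, and we denote its effect on imaginary parts by $Y\mapsto Y'$.

If $F$ is a point, then $S(Y)=Y$ and $Y'=0$. In the symplectic case
$$
Y=\begin{pmatrix}Y_1&Y_2\\{}^tY_2&Y_3\end{pmatrix},\qquad Y'=Y_1,\qquad
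S(Y)=Y_3-{}^tY_2Y_1^{-1}Y_2.
$$
In the orthogonal case with $\fu_F=\RR f$ we have $Y'=(Y,f)$ and
$S(Y)=\frac{Y^2}{2(Y,f)}f$. The map $S$ is concave, and it is invariant under
those elements of the normalizer of $F$ which act trivially on $\fu_F$
\cite[Chapter~III]{AMRT}.

If $F$ is not a point, it is a Siegel space, of genus $1$ in the orthogonal
case. The group $\Gamma$ induces an arithmetic symplectic group $\Gamma_F$
acting on it, and $L$ restricts to the bundle of weight $1$ modular forms. Let
$\varphi_F$ be the function attached to $\Gamma_F$. If $N\in\calN$ does not lie
in $\fu_F$, then $N'$ has rank one and $\exp N'\in\Gamma_F$. Hence
\begin{equation}\label{quotient}
\varphi_F(N')\geq1.
\end{equation}
If $F$ is a point we put $\varphi_F=0$.

\begin{proposition}\label{nef}
Let $D_\psi$ be a $\QQ$-Cartier boundary divisor on the perfect cone
compactification whose support function $\psi$ is concave and satisfies
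$0\leq\psi\leq\varphi$. Then $12L-D_\psi$ is nef.
\end{proposition}

\begin{proof}
Let $C$ be an irreducible curve on the neat cover. If $C$ meets the interior,
then $D_\psi.C\leq D.C\leq12L.C$ by Propositions~(\ref{intorth}) and
(\ref{intsiegel}).

Otherwise the generic point of $C$ lies in the stratum $Z$ of a cone $\sigma$.
Let $F$ be the boundary component for which $\calC_F$ contains the relative
interior of $\sigma$. By concavity there is a rational linear function $T$ on
$\fu_F$ with $T=\psi$ on $\sigma$ and $T\geq\psi\geq0$ on all cones in $\fu_F$.
We regard local sections $\xi$ of $\calO(-D_\psi)$ as functions, passing to a
power where necessary, and put
$$
\|\xi\|=|\xi|\,e^{2\pi T(S(Y))},\qquad Y=\on{Im}\tau.
$$
Near a point of $Z$ a generator is $\xi=e^{2\pi iT(\tau_3)}$, where $\tau_3$ is
the component of $\tau$ in $\fu_F\otimes\CC$ for some rational splitting. Then
$$
-\log\|\xi\|=2\pi\,T\big(\on{Im}\tau_3-S(Y)\big).
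$$
This function does not depend on $\tau_3$. It is convex in $Y$, hence
plurisubharmonic. The stabilizer of $\sigma$ acts on $\fu_F$ through a finite
group, which is trivial by neatness. We have thus defined a metric of
semipositive curvature on $\calO(-D_\psi)|_Z$.

It remains to estimate this metric at a point $s$ of the normalization of $C$
which does not map to $Z$. We lift the branch at $s$ to the torus embedding of
a zero-dimensional cusp. Then $s$ maps to the orbit of a cone $\sigma_1$ which
has $\sigma$ as a face. Let $N_j$ be the primitive generators of $\sigma_1$.
For all interior points close to the image of $s$ we can write
$$
Y=\sum c_jN_j+u,\qquad c_j\geq0,
$$
with $u$ in a compact subset of $\calC$. A local generator $\xi$ of
$\calO(-D_\psi)$ satisfies
$$
-\log|\xi|=2\pi\sum c_j\psi(N_j)+O(1).
$$
Let $y$ be the sum of the terms $c_jN_j$ with $N_j\in\fu_F$. Since
$Y-y\in\calC$, these terms contribute at most $T(y)\leq T(S(Y))$ to
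$\sum c_j\psi(N_j)$. The other terms contribute at most $\varphi_F(Y')$, by
(\ref{quotient}) and because $\psi(N_j)\leq1$. Therefore
$$
-\log\|\xi\|\leq2\pi\varphi_F(Y')+O(1),
$$
and by continuity this also holds on the punctured branch of $C$.

Let $t$ be a parameter at $s$, and let $N_s^F$ be the monodromy logarithm of
the induced map to $F/\Gamma_F$. On the branch we have
$Y'=-\frac1{2\pi}\log|t|\cdot N_s^F+O(1)$. The function $\varphi_F$ is bounded
above by a linear function which agrees with it at $N_s^F$. Hence
$$
-\log\|\xi\|+\varphi_F(N_s^F)\log|t|
$$
is bounded above, and so extends to a subharmonic function at $t=0$. This
shows that $-D_\psi|_C+\sum_s\varphi_F(N_s^F)[s]$ carries a singular metric of
semipositive curvature. Together with Proposition~(\ref{intsiegel}) for
$\Gamma_F$ we obtain
$$
D_\psi.C\leq\sum_s\varphi_F(N_s^F)\leq12L.C.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorems~(\ref{orth}) and (\ref{siegel})]
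The divisor $L$ is nef, and so is $12L-D$ by Proposition~(\ref{nef}). Since
$cL-D$ is ample for large $c$, the divisors with $a>12b>0$ are ample.

Conversely, a curve contracted in the Satake--Baily--Borel compactification has
$L.C=0$ and $D.C<0$. There is also a copy of the modular curve $X(1)$ with
$L.C=\frac1{12}$ and $D.C=1$. In the orthogonal case we vary $\tau_1$ and fix
$\tau_2$ in $\calD_{2U}\subset\calD_\Lambda$. In the symplectic case we vary one
factor in a product of elliptic curves with polarizations of degrees
$d_1,\ldots,d_g$. These two curves show that the stated conditions for nefness
and ampleness are necessary.

It remains to prove Theorem~(\ref{siegel})(ii). Suppose that
$aL-\sum b_iD_i$ is non-negative on the contracted curves. The fibres over the
boundary components of genus $g-1$ give $b_i\geq0$ (cf.\
\cite[Lemma~2.2]{Hu}). The toric curves over the zero-dimensional cusps show
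that the support function $\psi$ of $\sum b_iD_i$ is concave. As
$0\leq\psi\leq(\max b_i)\varphi$, the condition $a\geq12\max b_i$ is sufficient
by Proposition~(\ref{nef}).

For necessity, let $\Lambda$ be the symplectic lattice of type $\bd$. The
divisor $D_i$ corresponds to the orbit of a primitive vector $v\in\Lambda$. Let
$\langle\Lambda,v\rangle=k\ZZ$, so that $v/k$ has order $k$ in
$\Lambda^*/\Lambda$. This group has squarefree exponent. Hence there is
$u\in\Lambda\cap k\Lambda^*$ with $\langle v/k,u/k\rangle\equiv1/k$ modulo
$\ZZ$. Changing $u$ by an element of $k\Lambda$ we can arrange that
$\langle v,u\rangle=k$. Then $\ZZ v+\ZZ u$ is an orthogonal direct summand of
$\Lambda$. Varying the corresponding elliptic curve gives a copy of $X(1)$ on
which our divisor has degree $\frac a{12}-b_i$.
\end{proof}

\begin{proof}[Proof of the corollaries]
Corollary~(\ref{szpiro}) is obtained by combining Theorem~(\ref{k3}) with the
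Arakelov inequality $\deg f_*\omega_{X/C}\leq2q-2+m$ for non-isotrivial
families of K3 surfaces (see \cite{STZ}).

In Corollary~(\ref{canonical})(i) the divisor $D$ is the reduced boundary and
$K=nL-D$. For $n>12$ this is ample, since $12L-D$ is nef by
Proposition~(\ref{nef}). The singularities are toric. They are canonical
because $\varphi\geq1$ at every non-zero lattice point of every cone.

In (ii) the cover is branched of order $m$ along the boundary. Its canonical
divisor is therefore the pullback of $(g+1)L-\frac1mD$, and we can apply
Theorem~(\ref{siegel})(i).
\end{proof}

\end{document}
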